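\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\title{The Noether inequality for Gorenstein minimal $n$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{op}[thm]{Open problem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\numberwithin{equation}{section}
\begin{abstract}
Let $X$ be a Gorenstein minimal $n$-fold of general type, $n\ge 3$. We show that $K_X^n\ge \frac{n+1}{n}p_g-\frac{n^2+1}{n}$ for odd $n$, and that $K_X^n\ge \frac{4n-2}{3n-3}(p_g-n)-\frac{4}{n-1}$ for even $n$ unless $(K_X^n,p_g)=(9,n+7)$. Equality occurs in every dimension. Both inequalities extend to log canonical varieties which are canonical in codimension two, and there both are optimal.
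\end{abstract}
\maketitle

\section{\bf Introduction}

Noether's inequality $K^2\ge 2p_g-4$ draws the lower border in the geography of minimal surfaces of general type. In dimension $3$ the border is $K^3\ge\frac43p_g-\frac{10}{3}$. Kobayashi \cite{Kob} found 3-folds on this line. The inequality was proved by M.~Chen \cite{Ch} for canonically polarized 3-folds, by Catanese--Chen--Zhang \cite{CCZ} for smooth minimal ones, and by J.~A.~Chen and M.~Chen \cite{CC} for Gorenstein minimal ones. It is now known for all 3-folds of general type \cite{CCJ, CHJ}, and the extremal 3-folds are classified \cite{CHPZ}.

In any dimension there is an inequality $\mathrm{vol}\ge a_np_g-b_n$ with inexplicit constants \cite{CJ}, and there are explicit volume bounds when the canonical image has large dimension \cite{Kob, CEW}. J.~A.~Chen and Lai \cite{CL} generalized Kobayashi's examples and asked for a Noether inequality for $n$-folds with a Gorenstein minimal model.

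This paper extends the theorem of \cite{CC} to every dimension and every value of $p_g$. By a {\it Gorenstein minimal $n$-fold} we mean a projective $n$-fold with canonical singularities whose canonical divisor is Cartier and nef. The answer depends on the parity of $n$. Put
$$\sigma_n:=\frac{4n-2}{3n-3}=\frac43+\frac{2}{3(n-1)}.$$

\begin{thm}\label{main}
Let $X$ be a Gorenstein minimal $n$-fold of general type, $n\ge3$. If $n$ is odd, then
\begin{equation}\label{odd}
K_X^n\ge \frac{n+1}{n}\,p_g(X)-\frac{n^2+1}{n}.
\end{equation}
If $n$ is even and $(K_X^n,p_g(X))\ne(9,n+7)$, then
\begin{equation}\label{even}
K_X^n\ge \sigma_n\,(p_g(X)-n)-\frac{4}{n-1}.
\end{equation}
\end{thm}

By the base point free theorem, the canonical model of $X$ has Cartier canonical divisor. So Theorem \ref{main} is contained in the next statement, where $p_g(X):=h^0(X,K_X)$.

\begin{thm}\label{lc}
Let $X$ be a normal projective log canonical variety of dimension $n\ge3$ with $K_X$ ample and Cartier. If $n$ is even, assume also:
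\begin{itemize}
\item[$(*)$] $X$ is canonical outside a closed subset of codimension $\ge 3$.
\end{itemize}
Then the conclusions of Theorem \ref{main} hold for $X$.
\end{thm}

Theorem \ref{lc} is optimal in every dimension.

\begin{thm}\label{sharp} Let $n\ge 3$.
\begin{enumerate}
\item For odd $n$, equality holds in \eqref{odd} for smooth minimal $n$-folds with arbitrarily large $p_g$. For even $n$, the pair $(9,n+7)$ is realized by a smooth minimal $n$-fold.
\item For even $n$ and each integer $t\ge0$, there is $X$ as in Theorem \ref{lc} with $p_g=3(n-1)t+n+6$ and $K_X^n=(4n-2)t+8$, so that equality holds in \eqref{even}. For $t\le2$ it is Gorenstein minimal.
\item For even $n$, let $a_n$ be the lower limit of $K_X^n/p_g(X)$ over Gorenstein minimal $n$-folds of general type as $p_g\to\infty$. Then
$$\sigma_n\le a_n<\sigma_n+\frac1{(n-2)^2}.$$
\item For even $n$, without $(*)$ one can have $K_X^n=p_g-n+2$ with $p_g$ arbitrarily large.
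\end{enumerate}
\end{thm}

Thus the best slope for Gorenstein minimal $n$-folds is $1+\frac1n$ for odd $n$, and $\frac43+\frac{2}{3n}+O(n^{-2})$ for even $n$. We do not determine the last error term. The line \eqref{odd} comes from the examples of \cite{Kob, CL}. By \eqref{even}, an even-dimensional variety on that line with large $p_g$ has no Gorenstein minimal model.

The difficult case is the one where the fibres of the canonical map have degree one with respect to $K_X$. As in \cite{Ch, CCZ, CC}, we apply adjunction to the horizontal part of the base locus. The explicit resolution of terminal points used in \cite{CC} is not available in higher dimension, so we flatten the canonical map instead. All fibres then stay irreducible, the divisors involved become Cartier, and the problem descends to a surface section of the canonical image. The parity of $n$ enters through the discrepancy of a single divisor.

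The ground field is $\mathbb C$.

\section{\bf Fibrations of degree one and ruled surfaces}

We use adjunction in the following form \cite[\S4.1]{Kol}. Let $E$ be a prime divisor on a normal variety and let $\Delta\ge0$ be a divisor not containing $E$, with $K+E+\Delta$ Cartier. Then $K+E+\Delta$ pulls back to $K_{\tilde E}+\mathrm{Diff}$ on the normalization $\tilde E$, and $\mathrm{Diff}\ge0$.

The first lemma is an instance of the principle that the sectional genus of a fibre space is at least the genus of the base (cf. \cite{F2, Fk}).

\begin{lem}\label{genus}
Let $q:V\to P$ be a morphism from a normal projective variety of dimension $r+1$ onto a smooth curve. Let $L$ be a semiample and $q$-ample Cartier divisor of degree one on the fibres. Then $(K_{V/P}+rL)\cdot L^r\ge0$.
\end{lem}

\begin{proof}
If $r=0$, then $q$ is an isomorphism. Let $r\ge1$, let $V'\to V$ be a resolution and let $F'$ be a general fibre of $q':V'\to P$.

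Suppose that $h^0(K_{F'}+tL)>0$ for some $1\le t\le r$. Fujita's theorem \cite{F1}, applied to a cyclic cover, shows that the nonzero bundle $q'_*\OO(K_{V'/P}+tL)$ is nef. Hence $K_{V'/P}+tL$ is pseudo-effective, and the inequality follows.

Otherwise $L|_{F'}$ is the pull-back of $\OO(1)$ by a birational morphism $F'\to\bP^r$ \cite[(2.2)]{F2}. So the general fibre of $q$ is $(\bP^r,\OO(1))$. Every fibre is a Cartier divisor of degree one on a normal variety, hence integral, and has $h^0(L)\ge r+1$. Its $\Delta$-genus is therefore zero, so $L$ is free on it \cite[(4.2)]{F3} and maps it isomorphically onto $\bP^r$. Thus $V=\bP(\mathcal E)$ and $K_{V/P}+rL=q^*\det\mathcal E-L$. The intersection number is then zero.
\end{proof}

A {\it ruling} of a smooth projective surface $S$ is a fibration whose general fibre $\ell$ is $\bP^1$. For $A$ nef and big, we call $(S,A)$ a {\it scroll} if $A\cdot\ell=1$ for some ruling. Part (1) below goes back to Hartshorne \cite{Ha}.

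\begin{lem}\label{surf}
Let $A$ be a nef and big divisor on $S$ with $K_S\cdot A<0$, and write $(K_S+A)\cdot A=2g-2$.
\begin{enumerate}
\item If $(S,A)$ is not a scroll, then $A^2\le4g+4$ or $(A^2,g)=(9,1)$.
\item If $N\not\equiv0$ is a nef divisor, then $K_S+3N$ is pseudo-effective or $N\cdot\ell=0$ for some ruling.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Contract $(-1)$-curves orthogonal to $A$ as long as possible. On $\bP^2$ the claim is immediate. Otherwise $K_S^2\le8$, and $K_S+A$ is nef by the cone theorem. Hence $0\le(K_S+A)^2=K_S^2+4g-4-A^2$.

(2) Contract $(-1)$-curves orthogonal to $N$. If $K_S+3N$ is then not nef, it is negative on an extremal curve $\ell$ with $-K_S\cdot \ell\le3$. So $N\cdot\ell=0$, and $\ell$ can only be the fibre of a ruling.
\end{proof}

Next is a variant of Xiao's method \cite{X}.

\begin{lem}\label{xiao}
Let $q:S\to B$ be a ruling. Let $A,H$ be nef divisors with $H-A$ pseudo-effective, $A\cdot\ell=e$ and $H\cdot\ell\ge e+1$. Then
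$$H\cdot A\ge\frac{2(e+1)}{e+2}\,\big(h^0(A)-e-1\big).$$
\end{lem}

\begin{proof}
Assume $h^0(A)>0$, and let $\mathcal E\subset q_*\OO(A)$ be the subsheaf generated by global sections. It has rank $\le e+1$, so $\deg\mathcal E\ge h^0(A)-e-1$. Let its Harder--Narasimhan filtration have terms $\mathcal E_i$ of rank $r_i$ and slopes $\mu_1>\dots>\mu_s\ge\mu_{s+1}:=0$. Let $M_i\le A$ be the moving part defined by $\mathcal E_i$. Then $Q_i:=M_i-\mu_i\ell$ is nef \cite[Lemma 3]{X} and $Q_i\cdot\ell\ge r_i-1$. As $M_i\le M_{i+1}$, we get
\begin{gather*}
Q_{i+1}^2-Q_i^2\ge(2r_i-1)(\mu_i-\mu_{i+1})\qquad(i<s),\\
H\cdot A\ge H\cdot Q_s+(e+1)\mu_s\ge Q_s^2+(2r_s-1)\mu_s.
\end{gather*}
Summing gives $H\cdot A\ge2\deg\mathcal E-\mu_1$. Also $H\cdot A\ge(e+1)\mu_1$. Now eliminate $\mu_1$.
\end{proof}

\section{\bf The canonical family of varieties of degree one}

Let $X$ be as in Theorem \ref{lc}. Write $L$ for $K_X$ and for its pull-backs, and set $j:=p_g(X)-n$. The right hand sides of \eqref{odd} and \eqref{even} are
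$$j+1+\frac{j-1}{n}\qquad\text{and}\qquad\sigma_nj-\frac4{n-1}.$$
Both are $<1$ if $j\le0$ and $\le2j$ if $j\ge1$. So in this section and the next we assume
\begin{equation}\label{small} K_X^n<2j.\end{equation}

Let $\Sigma$ be the image of the canonical map $\varphi$. Set $d:=\dim\Sigma$, $k:=n-d$ and $w:=\deg\Sigma\ge j+k$. Take a resolution $W\to\Sigma$ and let $A$ be the pull-back of a hyperplane. Let $W_i\subset W$ be cut out by $i$ general hyperplanes. Put $C:=W_{d-1}$, a smooth curve of genus $g$, and $S:=W_{d-2}$ if $d\ge2$. Note that $h^0(W_i,A)\ge p_g(X)-i$. We begin with three remarks.

\begin{itemize}
\item[I.] If $F$ is the closure of a general fibre of $\varphi$, then $K_X^n\ge w(L^k\cdot F)$. Hence $w<2j$ and $L^k\cdot F=1$. In particular $F$ is irreducible.
\item[II.] By Clifford's theorem $A|_C$ is non-special. So $w\ge j+k+g$, and therefore $w>2g$.
\item[III.] We have $k\ge1$. Otherwise $\varphi$ is birational and we may let $W$ dominate $X$. An exceptional divisor over $X$ which meets $C$ lies in the fixed part $L-A$, and has discrepancy $\ge-1$. So $K_W\cdot C\ge w$ and $2g-2\ge nw$, contrary to II.
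\end{itemize}
We record that
\begin{equation}\label{basic}
j+1+g\le w<2j,\qquad w>2g,\qquad w\ge3.
\end{equation}
If $d\ge 2$, then $K_S\cdot A=2g-2-w<0$, so Lemma \ref{surf} applies to $(S,A)$.

\subsection*{The flat model}
Let $Y$ be the normalization of the closure of the graph of $\varphi$ in $W\times X$, with projections $f:Y\to W$ and $\pi:Y\to X$. The divisor $L$ is $f$-ample of degree one on the general fibre. So the fixed part of $\pi^*|K_X|$ has exactly one horizontal component $T$. It has multiplicity one and maps birationally to its image in $W\times X$.

By flattening, we choose $W$ so that the images of $Y$ and of $T$ in $W\times X$ are flat over $W$. If $\Sigma$ is a rational normal scroll, we also let $W$ dominate the corresponding projective bundle over $\bP^1$. The fibres of these two flat families are of pure dimension and of $L$-degree one, hence irreducible and generically reduced. Since a finite birational morphism is an isomorphism over smooth points, we obtain:
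\begin{quote}
{\it $Y\to W$ and $T\to W$ are equidimensional, have irreducible fibres, and are smooth at the generic point of every fibre.}
\end{quote}
So every vertical divisor on $Y$ is a pull-back, and we can write
$$\pi^*|K_X|=f^*|A|+T+f^*Z,\qquad K_Y=\pi^*K_X+aT+f^*R,$$
where $Z\ge0$ and $R$ are divisors on $W$ and $a\ge-1$ is an integer. In particular $T$ and $K_Y$ are Cartier. Define
$$c:=d-1-a\le d.$$
A general fibre $F$ of $f$ is normal with $K_F\sim(a+1)L$. Its sectional genus is an integer, so $(K_F+(k-1)L)\cdot L^{k-1}=a+k$ is even. That is,
\begin{equation}\label{parity} c\equiv n-1\pmod 2.\end{equation}

Consider the divisor classes $H:=f_*(L^{k+1})$ and $N:=f_*(L^k\cdot T)$ on $W$. Their degrees on a curve are the top self-intersections of $L$ on the parts of $Y$ and $T$ over that curve. So both are nef, and $H=A+Z+N$. Put
$$z:=Z\cdot C,\qquad \nu:=N\cdot C,\qquad D:=((d-2)Z-R)|_S.$$
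We keep the same letters for restrictions to $S$. The numbers $L^{n-i}\cdot(f^*A)^i$ do not increase with $i$. Taking $i=d-1$ and $i=d-2$ gives
\begin{align}
K_X^n&\ge H\cdot C=w+z+\nu,\label{v1}\\
K_X^n&\ge (H\cdot(A+Z))_S\qquad(d\ge2).\label{v2}
\end{align}

The next lemma compares discrepancies with the fixed part. It takes the place of the results of \cite[\S2]{CC}.

\begin{lem}\label{coef}
\begin{enumerate}
\item The divisor $(d-1)Z-R$ has coefficient $\ge0$ along every prime divisor meeting $C$. If $\nu>0$, then $c\ge0$.
\item The divisor $D$ has coefficient $\ge0$ along every curve $P\subset S$ with $H\cdot P>0$.
\item Let $Q\not\subset\mathrm{Supp}\,Z$ be a prime divisor with negative coefficient in $R$. Then that coefficient is $-1$ and $Q\cap C=\emptyset$. Under $(*)$, also $Q\cap S=\emptyset$.
\end{enumerate}
In particular $-z\le R\cdot C\le(d-1)z$.
\end{lem}

\begin{proof}
For $i\le d-1$, the variety $Y_i:=f^{-1}(W_i)$ is normal by Bertini's theorem. It has a birational morphism $\pi_i$ to the normalization $X_i$ of $\pi(Y_i)$. We have
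$$K_{Y_i}+\Delta_i\sim(i+1)L,\qquad\Delta_i:=\big((i-a)T+f^*(iZ-R)\big)|_{Y_i}.$$
We claim that $\pi_{i*}\Delta_i\ge0$. For $i=0$ it is zero. Assume the claim for some $i<d-1$, and add a general member of $|K_X|$. Then $Y_{i+1}+\Delta_i+(T+f^*Z)|_{Y_i}$ is the crepant pull-back of an effective divisor on $X_i$, in which $\pi_i(Y_{i+1})$ has coefficient one. The resulting different on $X_{i+1}$ is $\pi_{i+1*}\Delta_{i+1}$, which is therefore effective.

Now $i=d-1$ gives (1): the fibres of $f$ are not contracted, and $T|_{Y_{d-1}}$ is not contracted if $\nu>0$. Likewise $i=d-2$ gives (2).

In (3), the divisor $E=f^*Q$ is $\pi$-exceptional with discrepancy $-1$, and $\pi(E)\not\subset\mathrm{Bs}|K_X|$. So $\varphi$ maps $\pi(E)$ dominantly to the image $Q_0\subset\Sigma$ of $Q$, with fibres of dimension $\ge k$. Hence $\dim Q_0\le d-2$, and $\dim Q_0\le d-3$ under $(*)$.
\end{proof}

Define two more classes on $W$:
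\begin{align*}
\Lambda&:=f_*\big((K_{Y/W}+T+(k-1)L)\cdot L^{k-1}\cdot T\big),\\
\Lambda'&:=f_*\big((K_{Y/W}+kL)\cdot L^k\big).
\end{align*}
Substituting $T\sim L-f^*(A+Z)$ and $a+k+1=n-c$, we find
\begin{align}
\Lambda&=(n-c)N-(d-c)(A+Z)+R-K_W,\label{LW}\\
\Lambda'&=\Lambda+(n-c+1)(A+Z),\label{Lp}\\
\Lambda|_S&=(n-c)N+(c-2)(A+Z)-K_S-D.\label{LS}
\end{align}

\begin{lem}\label{pos}
Let $P$ be $C$ or any smooth curve on $S$. Then $\Lambda\cdot P\ge0$ and $\Lambda'\cdot P\ge0$. If $P$ is $C$ or a general fibre of a ruling of $S$, and if $N\cdot P=0$ or $k=1$, then $\Lambda\cdot P=0$.
\end{lem}

\begin{proof}
Let $Y_P$ and $T_P$ be the parts of $Y$ and $T$ over $P$, with normalizations $\tilde Y_P$ and $\tilde T_P$. Suppose $d\ge2$. Adjunction on $Y_{d-2}$ shows that $K_{Y/W}$ pulls back to $K_{\tilde Y_P/P}$ plus an effective divisor. Similarly $K_{Y/W}+T$ pulls back to $K_{\tilde T_P/P}+\Delta$ with $\Delta\ge0$. Here we apply adjunction twice, first to the normalization of $T|_{Y_{d-2}}$ and then to $\tilde T_P$. The first different contains no fibre, because the Cartier divisor $T$ is smooth over $W$ at the generic point of each fibre. If $d=1$, a single adjunction suffices. Lemma \ref{genus} now gives both inequalities.

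In the last assertion $Y_P$ is normal, and $T_P$ is an integral Cartier divisor on it. So $\Delta$ lies over $\mathrm{Sing}\,T_P$. If $k=1$, then $T_P\cong P$ and we are done. If $N\cdot P=0$, then $T_0:=\pi(T_P)$ has dimension $k-1$, since $L$ is ample on $X$. Hence $T_P\to P\times T_0$ is finite and birational. Thus $\tilde T_P=P\times\tilde T_0$, and $\Delta$ lies over $\mathrm{Sing}\,T_0$. All of $K_{\tilde T_P/P}$, $\Delta$ and $L$ come from the $(k-1)$-fold $\tilde T_0$, so $\Lambda\cdot P=0$.
\end{proof}

\begin{cor}\label{curve}
We have $c\ge0$ and
\begin{equation}\label{A} 2g-2+(1-c)w\le(n-c)\nu+(c-1)z.\end{equation}
If $\nu=0$ or $k=1$, then also
\begin{equation}\label{B} (c-1)w-(2g-2)\le(d-c+1)z.\end{equation}
\end{cor}

\begin{proof}
Since $K_W\cdot C=2g-2-(d-1)w$, formula \eqref{LW} gives
$$\Lambda\cdot C=(n-c)\nu+(c-1)w-(2g-2)-(d-c)z+R\cdot C.$$
Both inequalities follow from Lemmas \ref{coef} and \ref{pos}. If $c<0$, then $\nu=0$ and \eqref{A} forces $w\le1$, contrary to \eqref{basic}.
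\end{proof}

\subsection*{Scrolls}
Suppose that $d\ge 2$ and that $(S,A)$ is a scroll. Contracting the fibre components orthogonal to $A$ gives $\psi:S\to S_0=\bP(\mathcal E)$, where $A$ is the pull-back of the tautological class. The base curve has genus $g$, as $C$ is a section. Let $0\le\mu_-\le\mu_+$ be the minimal and maximal slopes of $\mathcal E$, so that $\mu_-+\mu_+=w$. The nef cone of $S_0$ is spanned by $\ell$ and $A-\mu_-\ell$. The pseudo-effective cone is spanned by $\ell$ and $A-\mu_+\ell$.

\begin{lem}\label{scroll}
Put $h:=H\cdot\ell$. Then $K_X^n\ge\frac{h^2}{2h-1}w$. If $h\ge2$, then $\mu_->0$. If $h=1$, then $c\le1$, and $c=0$ under $(*)$.
\end{lem}

\begin{proof}
Write $\psi_*H\equiv hA-\beta\ell$, so that $K_X^n\ge hw-\beta$. As $H$ is nef and $H-A$ is pseudo-effective, $\beta\le h\mu_-$ and $\beta\le(h-1)\mu_+$. Hence $(2h-1)\beta\le h(h-1)w$, which is the first claim. If $h\ge2$ and $\mu_-=0$, then $K_X^n\ge2w$, contrary to \eqref{small}.

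If $h=1$, then $Z\cdot\ell=N\cdot\ell=0$. By Lemma \ref{pos} and \eqref{LS}, $c=D\cdot\ell$. By Lemma \ref{coef}(3), a horizontal curve with positive coefficient in $D$ has coefficient one and is orthogonal to $A$. It must be the negative section of $S_0$, and under $(*)$ there is no such curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lc} for odd $n$]
By \eqref{parity}, $c$ is even. If $c=0$, then \eqref{A} gives $n\nu\ge w-2$, and
$$K_X^n\ge w+\frac{w-2}{n}\ge j+1+\frac{j-1}n.$$
Let $c\ge2$, so that $d\ge2$. If $(S,A)$ is a scroll, Lemma \ref{scroll} gives $K_X^n\ge\frac43w\ge\frac43(j+1)$, which is enough. Otherwise $w\le4g+5$, so $j-1\le3(g+1)$. By \eqref{B} we cannot have $z=\nu=0$. Therefore
$$K_X^n\ge w+1\ge j+1+(g+1)\ge j+1+\frac{j-1}{3}.\qedhere$$
\end{proof}

\section{\bf The even-dimensional case}

Let $n$ be even and write $\sigma:=\sigma_n$. Then $\sigma=\frac{14}{9}$ for $n=4$ and $\sigma<\frac32$ for $n\ge6$. By \eqref{parity}, $c$ is odd.

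If $d=1$, then $c=1$ and $a=-1$, while $\dim\pi(T)\ge k-1=n-2$. This contradicts $(*)$, so $d\ge2$. If $n=4$ and $c=3$, then $d=3$ and $k=1$. Now \eqref{B} gives $z>w$, contrary to \eqref{small}. So
$$c=1,\qquad\text{or}\qquad c\ge3\ \text{ and }\ n\ge6.$$
By Lemma \ref{coef}(3), every curve with positive coefficient in $D$ lies in $\mathrm{Supp}\,Z$.

\begin{thm}\label{non}
If $(S,A)$ is not a scroll, then \eqref{even} holds or $(K_X^n,p_g(X))=(9,n+7)$.
\end{thm}

\begin{proof}
The bound to be proved equals $\sigma(j-6)+8$. If $(w,g)=(9,1)$, then $j\le7$ and $K_X^n\ge9$. So the bound can fail only for $j=7$ and $K_X^n=9$.

By Lemma \ref{surf}(1) we may thus write $w=4g+4-t$ with $t\ge0$. Then $j\le3g+3-t$, and in particular $w\ge\frac43j$. If
\begin{equation}\label{goal}(n-1)(z+\nu)\ge2g-2-t,\end{equation}
then \eqref{v1} gives
$$K_X^n\ge\sigma(3g+3)-\frac{n}{n-1}t-\frac4{n-1}\ge\sigma j-\frac4{n-1}.$$
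For $c=1$, inequality \eqref{goal} follows from \eqref{A}.

Let $c\ge3$. Note that $-K_S\cdot A=w-2g+2=2g+6-t$. So \eqref{goal} holds if $\nu=0$, by \eqref{B}. It also holds if $K_S+3N$ is pseudo-effective. By Lemma \ref{surf}(2), we are left with a ruling such that $N$ is numerically a positive integral multiple of $\ell$. Put $e:=A\cdot\ell\ge2$. Then $\nu\ge e$, so
$$K_X^n\ge\tfrac43j+e.$$
By Lemma \ref{pos} and \eqref{LS}, $D\cdot\ell=2+(c-2)(A+Z)\cdot\ell>0$. Hence $Z\cdot\ell>0$ and $H\cdot\ell\ge e+1$. Since $h^0(S,A)\ge j+3$, Lemma \ref{xiao} gives
$$K_X^n\ge\frac{2(e+1)}{e+2}(j+2-e)=\frac32j+\frac{(e-2)(j-4e-4)}{2(e+2)}.$$
Use the first bound if $j\le6e$, and the second if $j>6e\ge4e+4$. In both cases $K_X^n\ge\frac32j$, which suffices because $n\ge6$.
\end{proof}

\begin{thm}\label{scr}
If $(S,A)$ is a scroll, then \eqref{even} holds.
\end{thm}

\begin{proof}
By Lemma \ref{scroll} we have $H\cdot\ell\ge2$ and $\mu_->0$. If $H\cdot\ell\ge3$, then $K_X^n\ge\frac95w>\sigma j$. So assume $(Z+N)\cdot\ell=1$.

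Since $\mu_->0$, a horizontal curve $P\not\subset\mathrm{Supp}\,Z$ has $H\cdot P\ge A\cdot P>0$. By Lemma \ref{coef}(2),(3) its coefficient in $D$ is zero. So all horizontal components of $D$ lie in $Z$.

\medskip
\noindent{\bf Case 1: $N\cdot\ell=1$.} Here $Z$ and $D$ are vertical. Put $Q:=A-\mu_-\ell$ and $s:=Q^2=\mu_+-\mu_-$. Then $\psi_*N\equiv Q+\tau\ell$ with $\tau\ge0$, and $\nu=\mu_++\tau\ge\frac w2$. So $K_X^n\ge\frac32w$, which settles $n\ge6$.

Let $n=4$, so that $c=1$. The class $\Lambda|_S$ is non-negative on smooth ample curves, hence on the nef class $Q$. We have
$$N\cdot Q=s+\tau,\qquad A\cdot Q=\mu_+,\qquad-K_S\cdot Q=s+2-2g.$$
Moreover $(Z+D)\cdot Q=(Z+D)\cdot A\ge0$ by Lemma \ref{coef}(1). So \eqref{LS} gives $\mu_+\le4s+3\tau+2$. As $w=2\mu_+-s$, we get $9\nu-5w=5s+9\tau-\mu_+\ge-2$. Therefore $K_X^n\ge\frac{14w-2}{9}>\frac{14}9j$.

\medskip
In the remaining cases $N\equiv\nu\ell$ and $Z|_S=\Gamma+Z_v$, where $\Gamma$ is a section and $Z_v$ is vertical. Put $\alpha:=A\cdot\Gamma>0$ and $z_v:=A\cdot Z_v$. Since $\Lambda\cdot\ell=0$, formula \eqref{LS} shows that
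\begin{equation}\label{DG}\mathrm{coeff}_\Gamma D=2c-2.\end{equation}

\noindent{\bf Case 2: $N\cdot\ell=0$ and $c=1$.} Now $D$ is vertical. Fibre components are smooth, so Lemma \ref{pos} shows that $\Lambda$ is zero on each of them. Hence $\Lambda|_S\equiv\lambda\ell$ with $\lambda=\Lambda\cdot C\ge0$. Intersect \eqref{LS} with $A$, and use $(Z_v+D)\cdot A\ge0$ from Lemma \ref{coef}(1). This gives
\begin{equation}\label{e1}(n-1)\nu\ge\alpha+\lambda-2.\end{equation}
From $\Lambda'\cdot\Gamma\ge0$ and \eqref{Lp} we get
\begin{equation}\label{e2}(A+Z)\cdot\Gamma\ge-\lambda/n.\end{equation}
As $H$ is nef, $H\cdot\Gamma\le\psi_*H\cdot\psi_*\Gamma$. Since $\psi_*\Gamma\equiv A-(w-\alpha)\ell$, this reads $(A+Z)\cdot\Gamma\le3\alpha+z_v-w$. Hence
\begin{equation}\label{e3}w\le3\alpha+z_v+\lambda/n.\end{equation}
By \eqref{v2} and \eqref{e2},
$$K_X^n\ge H\cdot A+H\cdot\Gamma\ge w+\alpha+z_v+2\nu-\lambda/n.$$
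Insert \eqref{e1} and \eqref{e3}, noting that $3(\sigma-1)=1+\frac2{n-1}$. The terms in $\alpha$ cancel, and
$$K_X^n-\sigma w\ge(2-\sigma)z_v+\Big(\frac2{n-1}-\frac\sigma n\Big)\lambda-\frac4{n-1}\ge-\frac4{n-1}.$$

\noindent{\bf Case 3: $N\cdot\ell=0$ and $c\ge3$.} It suffices to show $K_X^n\ge\frac32w$.

First we extend the ruling to $W$. By Kawamata--Viehweg vanishing, $h^1(\OO_{W_i})=h^1(\OO_S)=g$ for $i\le d-2$. If $g>0$, the Albanese map of $W$ sends $S$ onto a curve. As $A$ is nef and big, it also sends $W$ onto a curve, and we take the Stein factorization. If $g=0$, then $p_g(X)\ge h^0(W,A)=w+d$, so $\Sigma$ has minimal degree $w\ge3$. Its surface section is ruled by lines, so $\Sigma$ is a rational normal scroll, and $W$ maps to $\bP^1$ by our choice. The ruling of $S$ by lines is unique, by the Hodge index theorem and $w\ge 3$. In both cases we get a fibration $W\to B$ over a curve, whose general fibre $G_W$ meets $S$ in $\ell$. Put $G:=f^{-1}(G_W)$.

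Let $\Gamma_W$ be the component of $Z$ with $\Gamma_W|_S=\Gamma$. On the relative ample model of $A$ over $B$, all fibres have degree one and so are integral. The generic fibre is $\bP^{d-1}$, and $\Gamma_W$ cuts a hyperplane on it. So on this model $A\equiv\Gamma_W+(w-\alpha)G_W$. It follows that $L-(w-\alpha)G$ is pseudo-effective on $Y$. Thus
$$K_X^n\ge(w-\alpha)(L^{n-1}\cdot G),\qquad K_X^n\ge w+\alpha,$$
and $\alpha<w$ by \eqref{small}. If $L^{n-1}\cdot G\ge3$, these give $K_X^n\ge\frac32w$.

Suppose that $L^{n-1}\cdot G\le2$. The numbers $L^{n-1-i}\cdot(f^*A)^i\cdot G$ do not increase with $i$, and for $i=d-2$ we get $H\cdot\ell=2$. So they equal $2$ for all $i\le d-2$. Let $\bar G$ be the normalization of $\pi(G)$, and cut it successively by $d-1$ general members of $|K_X|$. In each of the first $d-2$ steps the moving part takes up the whole degree. As $L$ is ample, no fixed component appears. The last step gives a cycle $F+F'$. Here $F$ is the image of a general fibre of $f$, and $F'$ is the image of the fibre over $\Gamma\cap\ell$. Only $F'$ lies in the base locus.

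So $F'$ is a component of multiplicity one of a proper intersection of $d-1$ Cartier divisors. By \cite[Proposition 7.2]{Fu}, $\bar G$ is smooth at the generic point of $F'$. The centre on $\bar G$ of the prime divisor $E:=f^*\Gamma_W|_G$ contains $F'$ and lies in the base locus. It is therefore $F'$, and $E$ has discrepancy $\ge d-2$ over $\bar G$.

On the other hand, $K_G=L+(aT+f^*R)|_G$. The push-forward of $(aT+f^*R)|_G$ to $\bar G$ is effective, because by $(*)$ the components with negative coefficient have image of dimension $\le n-3$. Hence the coefficient of $\Gamma_W$ in $R$ is at least $d-2$. This means $\mathrm{coeff}_\Gamma D\le0$, which contradicts \eqref{DG}.
\end{proof}

Theorems \ref{non} and \ref{scr} complete the proof of Theorem \ref{lc}.

\section{\bf Varieties on and near the Noether lines}

Our construction follows \cite{Kob, CL}, in the toric form that Coughlan and Pignatelli \cite{CP} gave for 3-folds. For even $n$ we take a surface as the base.

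Let $V$ be a smooth projective toric variety such that $m:=n-\dim V\ge2$ is even. Let $A_1,\dots,A_m,M$ be nef divisors on $V$ with $A_1-M$ nef and
$$A_1+\dots+A_m=(m+1)M-K_V.$$
Let $\mathbf P\to V$ be the toric $\bP(1^m,2,m+3)$-bundle whose fibre coordinates $x_i$, $y$, $\zeta$ have classes $L-A_i$, $2(L-M)$, $(m+3)(L-M)$. Take a general $X\in|(2m+6)(L-M)|$. In its equation, the coefficient of $y^b\prod x_i^{b_i}$ has class $\sum b_iA_i+(2b-2m-6)M$.

The monomials $\zeta^2$ and $y^{m+3}$ have nonzero constant coefficients, and $m+3$ is odd. So $X$ is connected and lies in the smooth locus of $\mathbf P$. By adjunction $K_X=L|_X$. Both $|2K_X|$ and $|(m+3)K_X|$ are free, so $K_X$ is nef and descends to a Cartier divisor on the ample model. The direct image of $\omega_X$ on $V$ is $\bigoplus\OO(A_i)$. The equations $x_1=\dots=x_m=0$ cut out a section of $X\to V$ on which $L=M$. Consequently
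$$p_g(X)=\sum h^0(A_i),\qquad K_X^n=\mathsf h_{\dim V}(A_1,\dots,A_m,M),$$
where $\mathsf h_r$ is the complete symmetric polynomial of degree $r$.

By Bertini's theorem, $(\mathbf P,X)$ has a toric log resolution. A toric valuation $v\ne0$ gives weights $\ge0$ to the Cox coordinates, with sum $|v|$, and gives weight zero to at least one fibre coordinate. Its log discrepancy is $|v|$ minus the least weight of a monomial in the equation. Call $v$ {\it bad} if this is $\le0$. Away from the centres of bad valuations the pair is plt. There $X$ is normal and klt \cite[5.50, 5.51]{KM}, hence canonical.

A nef coefficient class always contains a monomial of weight zero. Let $v$ be bad and put $u:=|v|-v(\zeta)$. Looking at $\zeta^2$, $y^{m+3}$ and $x_1^{2m+6}$, we see that
\begin{equation}\label{bad}
\begin{gathered}
v(\zeta),\,v(y),\,v(x_1)>0,\qquad v(x_l)=0\ \text{ for some } l\ge2,\\
\text{every monomial has weight }\ge|v|\ge2u.
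\end{gathered}
\end{equation}

\begin{ex}\label{ex1}
If all $A_i-M$ are nef, the linear system is free and $X$ is smooth. For odd $n$, take $V=\bP^1$, $\deg M=t\ge0$, $\deg A_1=t+2$ and $\deg A_i=t$ for $i\ge2$. Then $K_X^n=(n+1)t+2$ and $p_g=nt+n+1$, which gives equality in \eqref{odd}. For even $n$, take $V=\bP^2$, $A_1=-K_V$ and $M=A_2=\dots=A_m=0$. Then $(K_X^n,p_g)=(9,n+7)$.
\end{ex}

\begin{ex}\label{ex2}
Let $n$ be even and $V=\mathbb F_{2t}$, with fibre $\ell$. Let $s_0,s_\infty$ be the Cox coordinates of the sections $\Gamma_0$ and $\Gamma_\infty\sim\Gamma_0+2t\ell$. Take $M=t\ell$, $A_1=(m+1)M-K_V$ and $A_i=0$ for $i\ge2$. Then $A_1-M=2\Gamma_\infty+((m-2)t+2)\ell$ is nef, and
$$K_X^n=(4n-2)t+8,\qquad p_g=3(n-1)t+n+6.$$

Let $v$ be bad, and let $\Pi$ be the product of all Cox coordinates other than $\zeta$. The monomial $\Pi^2x_l^2$ occurs in the equation and has weight $2u\le|v|$. So $(\mathbf P,X)$ is log canonical. The coefficient of $x_1^2x_l^{2m+4}$ has class $4\Gamma_0+4\ell$. Hence $2v(x_1)+4v(s_0)\ge2u$, which forces $v(s_0)>0$. Thus $X$ is canonical outside $\{x_1=y=\zeta=s_0=0\}$, a set of codimension $3$ in $X$. So $X$ is normal and log canonical, and its ample model satisfies the hypotheses of Theorem \ref{lc}.

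Now let $t\le2$. The monomials $x_1^2x_l^{2m+4}s_0^3s_\infty$ and $x_1^2y^3x_l^{2m-2}s_\infty^4$ have the nef coefficient class $(4-2t)\ell$. Since $v(s_0)>0$, we have $v(s_\infty)=0$. By \eqref{bad}, both $3v(s_0)$ and $3v(y)$ are at least $2v(s_0)+2v(y)$. This is impossible, so $X$ is canonical.
\end{ex}

\begin{ex}\label{ex3}
Let $n$ be even, let $V=\bP^1\times\bP^1$ with a fibre $\ell$, and let $t\ge1$. Put
$$\alpha_i:=3^{m-i}t\ \ (2\le i\le m),\qquad\beta:=\sum\alpha_i<\tfrac32\alpha_2,\qquad\tau:=(m+1)\alpha_2-\beta.$$
Take $M=\tau\ell$, $A_i=\alpha_i\ell$ for $i\ge2$, and $A_1=((m+1)\tau-\beta)\ell-K_V$. The monomial $x_1^2yx_2^{2m+2}$ has coefficient class $-2K_V$. For $2\le i<m$, the monomial
$$x_1^2y^2x_2^2\cdots x_{i-1}^2\,x_i\,x_{i+1}^{2(m-i)+3}$$
has coefficient class $-2K_V+2\sum_{r>i}(\alpha_{i+1}-\alpha_r)\ell$. All these classes are nef. For a bad $v$, the last line of \eqref{bad} gives in turn $v(x_2)>0,\dots,v(x_m)>0$, contradicting the first line. So $X$ is Gorenstein minimal, with
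$$K_X^n=(4n-2)\tau-2\beta+8,\qquad p_g=(3n-3)\tau-2\beta+n+6.$$
The ratio $\theta:=2\beta/\tau<\frac6{2n-5}$ does not depend on $t$. Letting $t\to\infty$, we get
$$a_n\le\frac{4n-2-\theta}{3n-3-\theta}<\sigma_n+\frac{2(n+1)}{3(n-1)(n-3)(2n-1)}<\sigma_n+\frac1{(n-2)^2}.$$
\end{ex}

\begin{ex}\label{ex4}
This imitates the contraction of a section of an elliptic surface. Let $n$ be even, and let $A_1$ be a divisor of degree $t\ge2$ on an elliptic curve $B$. Consider the $\bP(1^{n-1},2,n+1)$-bundle over $B$ whose coordinates have classes $L-A_1,L,\dots,L,2L,(n+1)L$. A general $X'\in|(2n+2)L|$ is smooth, and $K_{X'}$ is the pull-back of $A_1$. The first coordinate cuts out a smooth divisor $T=B\times T_0$, and $K_{X'}+T=L$. The systems $|2L|$ and $|(n+1)L|$ are free on $X'$ and contract the factor $B$ of $T$. So the ample model $X$ is log canonical, and $K_X$ is ample and Cartier. We have $K_X^n=t$ and $p_g=t+n-2$.
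\end{ex}

Examples \ref{ex1}--\ref{ex4} and Theorem \ref{main} prove Theorem \ref{sharp}. Its third part leaves the following question.

\begin{op}
Let $n\ge4$ be even. What is the exact value of $a_n$ in the interval $[\sigma_n,\sigma_n+(n-2)^{-2})$?
\end{op}

\end{document}
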